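\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\KK{\mathbb K}
\def\fg{\mathfrak g}
\def\fsl{\mathfrak{sl}}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cR{\mathcal R}
\def\cY{\mathcal Y}
\def\cE{\mathcal E}
\def\vac{\mathbf 1}
\def\bm{\mathbf m}
\def\ve{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Diagonal cosets and logarithmic vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diagonal coset $C^{k_1,k_2}=\mathrm{Com}(V^{k_1+k_2}(\fsl_2),V^{k_1}(\fsl_2)\otimes V^{k_2}(\fsl_2))$ is a two-parameter vertex algebra, known to be the affine coset of the large $N=4$ superconformal algebra. We prove that its simple quotient is $C_2$-cofinite and not rational at all rational points of the triangle $k_1,k_2>-2$, $k_1+k_2<-2$, apart from an exceptional set that is locally contained in an algebraic curve. Logarithmic $C_2$-cofinite vertex algebras are therefore dense in an open region of the real parameter plane. We identify these algebras with the relative semi-infinite cohomology of three admissible affine vertex algebras, and we compute their characters. The proof uses no strong generators.
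\end{abstract}

\maketitle

\section{Introduction}

Vertex algebras that are $C_2$-cofinite but not rational are the chiral algebras of finite logarithmic conformal field theories. Their modules form finite braided tensor categories that are not semisimple \cite{Hu}. Examples have been hard to find. The basic ones are the triplet algebras \cite{AM} and the even parts of symplectic fermions \cite{Abe}. The algebras $\mathcal W_{p,q}$ are also $C_2$-cofinite \cite{TW}, but they are not simple. Further examples were recently found among $\mathcal W$-algebras at nonadmissible levels \cite{AV,LD}.

Cosets are usually regarded as a source of \emph{rational} vertex algebras, as in the realization of the minimal series $\mathcal W$-algebras \cite{ACL}. The first diagonal coset with two continuous parameters is
\[
C^{k_1,k_2}=\mathrm{Com}\big(V^{k_1+k_2}(\fsl_2),\,V^{k_1}(\fsl_2)\otimes V^{k_2}(\fsl_2)\big).
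\]
Feigin and Semikhatov related it to $\mathfrak d(2,1;a)$ \cite{FS}. Creutzig, Feigin and Linshaw \cite{CFL} identified it with the affine coset of the large $N=4$ superconformal algebra, found its generic strong generators, and began the study of its simple quotients $C_{k_1,k_2}$. They conjectured strong rationality when one level is a positive integer and the other is admissible.

We consider a different part of the plane, where no level is a positive integer. There $C_2$-cofiniteness turns out to be the rule, and the algebras are logarithmic.

\subsection{Results}
Put $k_3=-4-k_1-k_2$ and $\kappa_i=k_i+2$, so that
\[
\kappa_1+\kappa_2+\kappa_3=2 .
\]
The coset is symmetric in the three levels, and its central charge is $c=3-6\sum_i\kappa_i^{-1}$. For $\delta>0$ let $T_\delta$ be the real triangle $\kappa_1,\kappa_2,\kappa_3\geq\delta$. Call a line in the plane \emph{oblique} if no $\kappa_i$ is constant on it.

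\begin{main}\label{main1}
For every $\delta>0$ there is a proper algebraic subset $Z_\delta$ of the plane, containing no oblique line, such that $C_{k_1,k_2}$ is $C_2$-cofinite and not rational at every rational point of $T_\delta\setminus Z_\delta$.
\end{main}

\begin{main}\label{main2}
At these points the relative semi-infinite cohomology of $L_{k_1}(\fsl_2)\otimes L_{k_2}(\fsl_2)\otimes L_{k_3}(\fsl_2)$ is concentrated in degree zero, and it is isomorphic to $C_{k_1,k_2}$. The character is given by \eqref{eq:char}. It is the sum of a nonzero theta series of weight one and a modular function of weight zero.
\end{main}

\begin{cor}
The points at which $C_{k_1,k_2}$ is $C_2$-cofinite and not rational are dense in the triangle $\kappa_1,\kappa_2,\kappa_3>0$, and their central charges are dense in $(-\infty,-24]$. In particular, $C_{k,k}$ has these properties for all rational $k\in(-2,-1)$ outside a discrete subset of this interval.
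\end{cor}

These algebras are simple, self-dual and of CFT type, and have no fields of weight one. We know of no earlier family of simple logarithmic $C_2$-cofinite vertex algebras that is dense in a two-dimensional parameter space. The set $Z_\delta$ is defined using determinants that we do not evaluate. Some exception is necessary, as the point $k_1=k_2=k_3=-4/3$ shows; see Remark \ref{rem:center}. The cohomology at that point arises in four-dimensional gauge theory, and Buican and Nishinaka conjectured that it is a doublet algebra \cite{BN}; see also \cite{Yo}. The rationality conjecture of \cite{CFL} concerns lines outside our triangle, and we do not address it.

The proof uses three fields $\phi_{12},\phi_{13},\phi_{23}$, built from intertwining operators. In section \ref{sec:generic} we show by a classical limit that $L_{-2}^\ell\vac$ is a combination of words of length $o(\ell)$ in their modes. In section \ref{sec:criterion} we show that a vector orthogonal to $C_2$ is almost annihilated by the high modes of these fields. Together these facts bound the weight of such a vector. Section \ref{sec:simple} contains the identification with the coset and the character computation.

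For orbifolds, $C_2$-cofiniteness was proved by Miyamoto for cyclic groups \cite{Mi} and by Riesen for all finite groups \cite{Ri}. Riesen constrains a cluster of fields that fuses into the subalgebra, and he inserts auxiliary pairs that are later removed by taking a vacuum coefficient. Section \ref{sec:criterion} has the same two ingredients. Here, however, the fields are multivalued and there is no ambient $C_2$-cofinite algebra, so we work with subharmonic functions in place of his differential equations. A different analytic approach, for unitary vertex algebras, is given in \cite{DRXZ}.

\section{Background}

We write $\fg=\fsl_2$, and $E_\lambda$ for the simple $\fg$-module of dimension $\lambda+1$. Modes are indexed so that $u_m$ lowers conformal weight by $m$.

\subsection{Affine vertex algebras}
Let $\kappa=k+2\neq0$. The Weyl module $V^k(\lambda)$ has lowest weight $h_\lambda=\lambda(\lambda+2)/4\kappa$. Its simple quotient $L_k(\lambda)$ is self-dual, and the two coincide if $\kappa$ is irrational. For $\kappa=p/p'>0$ in lowest terms with $p\geq2$, we use the following facts.
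\begin{itemize}
\item[(a)] If $p\mid\lambda+1$, then $V^k(\lambda)$ is simple. The other weights form chains $\lambda_0<\lambda_1<\cdots$ with $\lambda_0\leq p-2$, and there are exact sequences \cite{MY}
\begin{equation}\label{eq:ses}
0\to L_k(\lambda_{m+1})\to V^k(\lambda_m)\to L_k(\lambda_m)\to0 .
\end{equation}
\item[(b)] The $L_k(\lambda)$ with $\lambda\leq p-2$ are the simple objects of a rigid semisimple vertex tensor category, with the fusion rules of level $p-2$ \cite{CHY}.
\end{itemize}

If $(\lambda+1)/\kappa\notin\ZZ$, there are intertwining operators $\cY^\pm(v,z)$, $v\in E_1$, from $V^k(\lambda)$ to $V^k(\lambda\pm1)$; see \cite{TK,MY}. They satisfy
\begin{equation}\label{eq:ward}
[J^x_m,\cY^\pm(v,z)]=z^m\,\cY^\pm(xv,z),\qquad x\in\fg .
\end{equation}
Let $\cY_m$ be the component from $E_1\otimes E_\lambda$ to degree $m$ of the target. Then $\cY_0$ is a Clebsch--Gordan projection, and the Knizhnik--Zamolodchikov (KZ) equation reads
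\begin{equation}\label{eq:kz}
\cY_m\circ(m+h_{\lambda\pm1}-\mathbf h)=\frac1\kappa\sum_{j=1}^m\sum_aJ^{x^a}_{-j}\,\cY_{m-j}\circ(x_a\otimes1).
\end{equation}
Here $x_a,x^a$ are dual bases of $\fg$, and $\mathbf h$ acts by $h_\mu$ on $E_\mu\subseteq E_1\otimes E_\lambda$. Since $h_{\lambda+1}-h_{\lambda-1}=(\lambda+1)/\kappa$, these equations determine $\cY^\pm$, and its matrix coefficients are rational in $\kappa$. In case (b), if $\lambda$ and $\lambda\pm1$ lie in $[0,p-2]$, this uniqueness shows that $\cY^\pm$ descends to the simple quotients.

\subsection{Relative semi-infinite cohomology}
Let $N$ be a positive energy module of level $-4$ with finite-dimensional weight spaces. We write $H^\bullet(N)$ for the cohomology of the relative complex $(N\otimes\widetilde{\mathcal F})^\fg$, where the ghost algebra $\widetilde{\mathcal F}$ is generated by the $b^x$ and $\partial c^x$, of weight one and degrees $-1$ and $1$; see \cite{FGZ} and \cite[Section 2]{CFL}. We use Poincar\'e duality $H^j(N)^*\cong H^{-j}(N^*)$, and the semi-infinite Shapiro lemma \cite{FGZ,Vo}: for $N'$ of level $-4-k$,
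\begin{equation}\label{eq:shapiro}
H^\bullet(N'\otimes V^k(\lambda))\cong H^\bullet(\fg[t],\fg;N'\otimes E_\lambda).
\end{equation}
In particular, this cohomology vanishes in negative degrees. Also, $a\mapsto a\otimes\vac\otimes\vac$ identifies the coset with $H^0(W)$, where $W=V^{k_1}(\fg)\otimes V^{k_2}(\fg)\otimes V^{k_3}(\fg)$.

Now let $\kappa_i=p_i/p_i'>0$ be in lowest terms, with all $p_i\geq3$. Let $\Lambda$ be the finite set of triples $\lambda$ with $0\leq\lambda_i\leq p_i-2$ and $\sum\lambda_i$ even. Put
\[
M_\lambda=H^\bullet\big(L_{k_1}(\lambda_1)\otimes L_{k_2}(\lambda_2)\otimes L_{k_3}(\lambda_3)\big),\qquad \cH=M_0,\qquad U=\cH^0 .
\]
Then $\cH$ is a vertex operator superalgebra of CFT type with central charge $c$. The invariant form on the complex induces a nondegenerate pairing of $\cH^j$ with $\cH^{-j}$. Hence $\cH$ and $U$ are simple and self-dual.

\subsection{The fields $\phi_{ij}$}
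Let $\sum v\otimes v'$ span $(E_1\otimes E_1)^\fg$. For $i<j$, a \emph{field of type $ij$} is an operator
\[
\phi(z)=\sum\cY^\pm(v,z)\otimes\cY^\pm(v',z)=\sum_m\phi_mz^{-m-h},\qquad h=\frac3{4\kappa_i}+\frac3{4\kappa_j},
\]
acting on the tensor factors $i$ and $j$, with any choice of the two signs. By \eqref{eq:ward} it commutes with the diagonal currents. It therefore induces operators $M_\lambda\to M_{\lambda'}\{z\}$ of cohomological degree zero, where $\lambda'$ is obtained by changing $\lambda_i$ and $\lambda_j$ by $\pm1$. Any $\lambda\in\Lambda$ is joined to $0$ by at most $r=p_1+p_2+p_3$ such steps. A \emph{word of length $n$} is a vector $\phi^1_{m_1}\cdots\phi^n_{m_n}\vac\in U$, formed along a path from $0$ to $0$.

Let $\phi$ lead from $\lambda$ to $\lambda'$, and let $\phi'$ be the field of the same type that leads back. Then
\begin{equation}\label{eq:pair}
(z-z')^{2h}\,\phi'(z)\phi(z')\longrightarrow a\cdot\mathrm{id},\qquad a\neq0,\qquad\text{as }z\to z',
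\end{equation}
and the left side is holomorphic in $(z-z')^{1/p_1p_2p_3}$. Indeed, by (b) the product in each tensor factor expands in the channels $L_k(0)$ and $L_k(2)$. The exponents of the second channel exceed those of the first by $2/\kappa>0$, and the coefficient of the first is nonzero by rigidity.

The following energy bounds are proved in Appendix \ref{app}. The norms need not be invariant.

\begin{prop}\label{prop:energy}
Suppose $\kappa\in T_\delta$, and put $B=8+8/\delta$. There are norms on the weight spaces of the $M_\lambda$, and constants $C,C_m$, such that for $a$ of weight $w$,
\[
\|\phi_ma\|\leq C(1+w+w')^B\|a\|,\qquad \|L_ma\|\leq C_m(1+w)\|a\| ,
\]
where $w'=w-m$.
\end{prop}

The constants depend on the point $\kappa$, but the exponent $B$ depends only on $\delta$.

\subsection{Single-valued products}
Fix $\lambda\in\Lambda$, and a type for each of the variables $z_1,\dots,z_n$. Let $F(z)$ run over the products of $n$ fields of these types, in any order and along any path from $0$ to $\lambda$. Each product converges where the $|z_j|$ decrease from left to right.

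\begin{lemma}\label{lem:P}
There are a constant $K$ and finitely many homogeneous operator-valued functions $P_\alpha(z)$ on $U$, whose matrix coefficients are Laurent polynomials, with the following properties.
\begin{enumerate}
\item For each radial order, $P_\alpha=\sum_Fc_{\alpha,F}F$, summed over the products in that order. The scalar functions $c_{\alpha,F}$ are bounded for $|z_j|\leq1$ and regular at $z_j=0$.
\item Each analytic continuation of $F$ equals $\sum_\alpha s_{F,\alpha}P_\alpha$. On bounded sets, and on any fixed finite set of sheets, $|s_{F,\alpha}|\leq C\prod_{i<j}|z_i-z_j|^{-K}$.
\item If $\lambda=0$, each derivative of $P_\alpha$ of order $j$ at $(1,\dots,1)$ equals $Y(u,1)$ for some homogeneous $u\in U$ of weight at most $j+K$. The span of these $u$ contains all words with the given types.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the tensor product of the three local systems of conformal blocks on the space of $n$ distinct points of $\CC$. In the $i$th factor, $L_{k_i}(1)$ is inserted at the points whose type involves $i$, and $L_{k_i}(\lambda_i)$ at infinity. By (b), the products in a given order are the components, in a flat frame, of one operator-valued section $\mathbf F$ of $\mathcal L\otimes\mathcal O$, defined for $z_j\neq0$. Other orders and analytic continuations correspond to other flat frames.

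By \eqref{eq:ward}, every matrix coefficient of $\mathbf F$ is a combination, with Laurent polynomial coefficients, of finitely many top-level matrix coefficients $\Psi$. These solve KZ equations, so they are homogeneous, translation invariant and of moderate growth.

By \cite{De}, the translation invariant sections of moderate growth form a finitely generated projective module over the regular functions. Its dual is the corresponding module for $\mathcal L^*$. Choose homogeneous sections $s_\alpha$ and dual sections $c_\alpha$ with $\sum s_\alpha\otimes c_\alpha=\mathrm{id}$. Multiply $c_\alpha$ and divide $s_\alpha$ by a high power of $\prod(z_i-z_j)$. Then the $c_\alpha$ are bounded as in (1), and all $\langle c_\alpha,\Psi\rangle$ are polynomials. Now $P_\alpha=\langle c_\alpha,\mathbf F\rangle$ satisfies (1) and (2).

For $\lambda=0$, associativity and translation invariance give
\[
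P_\alpha(z)=Y\big(P_\alpha(z_1-1,\dots,z_n-1)\vac,\,1\big),
\]
and $P_\alpha(z)\vac$ is a power series. Its Taylor coefficients are the vectors $u$. Their weights are determined by homogeneity, and by (2) their span contains the coefficients of each $F(z)\vac$.
\end{proof}

\section{Generic structure of the weight spaces}\label{sec:generic}

In this section we prove that short words suffice.

\begin{thm}\label{thm:short}
Let $\mathfrak l$ be an oblique line and $\ve>0$. There are positive integers $n,\ell$ with $n\leq\ve\ell$, and a polynomial $D$ that is not identically zero on $\mathfrak l$, with the following property. At every positive rational point where $D\neq0$ and all $p_i\geq n+2$, the vector $L_{-2}^\ell\vac\in U$ is a linear combination of words of length at most $n$.
\end{thm}

We first treat the classical limit. Fix distinct complex numbers $s_1=0,s_2,s_3$. Let
\[
\cR=\CC[\mathrm{SL}_2\times\mathrm{SL}_2]\otimes\CC[X,X',X'',\dots],
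\]
where $X^{(m)}$ is a generic element of $\fg$, of weight $m+1$. Let $g_2,g_3$ be the two generic elements of $\mathrm{SL}_2$, and put $g_1=1$. Make $\cR$ a differential algebra by $g_i'=s_ig_iX$.

The entries of the matrices $(g_ig_j^{-1})^{(m)}$ generate $\cR$. Let $\deg a$ be the least degree of a polynomial in these entries that represents $a$. The group $\mathrm{SL}_2^3$ acts by $g_i\mapsto t_ig_it_1^{-1}$ and $X\mapsto t_1Xt_1^{-1}$. Its ring of invariants is $\cI=\CC[X,X',\dots]^{\mathrm{SL}_2}$.

\begin{lemma}\label{lem:classical}
For every $\ve>0$ and all large $w$, each element of $\cI$ of weight $w$ has degree at most $\ve w$.
\end{lemma}

\begin{proof}
The entries of $X^{(m)}$ have degree at most $2$. By Weyl's theorem \cite{We}, $\cI$ is generated by quadrics and cubics in the $X^{(m)}$, and these have degree at most $6$. All but finitely many generators thus have degree at most $\ve/2$ times their weight. It therefore suffices to show that $\deg(u^j)=o(j)$ for each $u\in\cI$.

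Consider the submultiplicative norm $\|a\|=2^{\deg a}$ on $\cR$. By \cite[Theorem 1.3.1]{Be}, $\lim\|u^j\|^{1/j}$ is the maximum of $|u|$ over all multiplicative seminorms bounded by $\|\cdot\|$. Such a seminorm is nonarchimedean and trivial on $\CC$. We must show that $|u|\leq1$.

Replace $|a|$ by $\sup_m|a^{(m)}|$. This is the supremum norm of the Taylor series $\sum a^{(m)}z^m/m!$, so it is again bounded and multiplicative. Passing to the completed residue field, we obtain a valued differential field $\KK$ in which $|a'|\leq|a|$.

Adjoin an eigenvalue $\mu$ of $X$ to $\KK$. The inequality $|a'|\leq|a|$ persists: if $\mu\notin\KK$, then $|a+b\mu|=\max(|a|,|b\mu|)$ and $\mu'/\mu=(\mu^2)'/2\mu^2$. Choose $v\neq0$ with $Xv=\mu v$. For $s=s_i$ put $\nabla_s=\partial+sX$, so that $(g_iv)'=g_i\nabla_sv$.

Suppose first that $v'=av$. Then $a+s\mu$ is the logarithmic derivative of a coordinate of $g_iv$, so $|a+s\mu|\leq1$ for each $s=s_i$. Hence $|\mu|\leq1$. The $X^{(m)}$ are simultaneously triangular, with diagonal entries $\pm\mu^{(m)}$, and so $|u|\leq1$.

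Otherwise $v,v'$ is a basis. Write $v''=av'+bv$ and $Xv'=-\mu v'+ev$. Then
\[
\nabla_s^2v=a\nabla_sv+b_sv,\qquad b_s=b+s(e+\mu'-a\mu)+s^2\mu^2 .
\]
The two coordinates of $g_iv$ are independent solutions of $y''=ay'+b_sy$. Hence $\partial^2-a\partial-b_s=(\partial-l_2)(\partial-l_1)$, where $l_1,l_2$ are logarithmic derivatives of elements of $\KK$. It follows that $|a|,|b_s|\leq1$. As $b_s$ is quadratic in $s$ and there are three values of $s$, we get $|b|,|\mu|,|e|\leq1$. So $\partial$ and $X$ preserve the lattice spanned by $v,v'$ over the valuation ring. The same holds for $X^{(m)}=[\partial,X^{(m-1)}]$, and again $|u|\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:short}]
The fields $\phi$ also act on tensor products of Weyl modules. Words then define cocycles in $W$, with coefficients rational in $\kappa$.

The Euler characteristic of the relative complex of $W$ in weight $w$ is $\dim\cI_w$. If all three levels are irrational, \eqref{eq:shapiro} and duality show that the cohomology lies in degree zero. By semicontinuity, the inequality $\dim H^0(W)_w\leq\dim\cI_w$ holds on a Zariski open set that meets $\mathfrak l$.

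Let $\varpi$ take the component of a cochain without ghosts, and then reduce it modulo the negative modes of the first and of the diagonal currents. The target of $\varpi$ is identified with $V^{k_3}(\fg)$. The map $\varpi$ kills coboundaries, since the component without ghosts of a coboundary lies in the image of the negative diagonal modes.

Parametrize $\mathfrak l$ by $\kappa_i=\alpha_i/\hbar+\mathrm{const}$, where $\alpha_i\neq0$ and $\sum\alpha_i=0$. Use PBW bases in the rescaled modes $A^{(i)}_{-m}=J^{(i)}_{-m}/\kappa_i$. These commute modulo $\hbar$. By \eqref{eq:ward} they also commute with $\cY^\pm$ modulo $\hbar$. By \eqref{eq:kz}, $\cY^\pm$ is regular at $\hbar=0$, and there it becomes
\[
a\otimes e\mapsto a\cdot\cY_0\big(g_i(z)v\otimes e\big),\qquad g_i'=g_iA^{(i)}(z),\quad g_i(0)=1 .
\]
Here $a$ is a polynomial in the $A^{(i)}_{-m}$, $e\in E_\lambda$, and $A^{(i)}(z)=\sum_{m\geq1}A^{(i)}_{-m}z^{m-1}$ is regarded as a series with values in $\fg$. Thus a field of type $ij$ becomes multiplication by $g_i(z)g_j(z)^{-1}$, followed by Clebsch--Gordan projections.

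At $\hbar=0$ the map $\varpi$ imposes $A^{(1)}=0$ and $\sum\alpha_iA^{(i)}=0$. So $A^{(i)}=s_iX$ with $(s_1,s_2,s_3)=(0,-\alpha_3/\alpha_2,1)$, and these numbers are distinct. As the path varies, the compositions of Clebsch--Gordan projections span all invariant functionals. The limits of the words of length at most $n$ therefore span the invariants of degree at most $n$ in $\cR$.

By Lemma \ref{lem:classical}, we can choose $\ell$ and $n\leq\ve\ell$ so that these limits span $\cI_{2\ell}$. Hence there are $\dim\cI_{2\ell}$ words of weight $2\ell$ whose images under $\varpi$ are independent on a Zariski open set that meets $\mathfrak l$. On the intersection of the two open sets, these words span $H^0(W)_{2\ell}$. Choose $D$ to vanish outside this intersection but not on all of $\mathfrak l$.

If all $p_i\geq n+2$, the intertwining operators involved descend to the simple quotients. The resulting expression for $L_{-2}^\ell\vac$ then holds in $U$.
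\end{proof}

\section{A criterion for $C_2$-cofiniteness}\label{sec:criterion}

\begin{thm}\label{thm:criterion}
Let $\kappa\in T_\delta$ be rational, with all $p_i\geq3$. Suppose that $L_{-2}^\ell\vac$ is a linear combination of words of length at most $n_0$, where $\ell\geq8Bn_0>0$. Then $U$ is $C_2$-cofinite.
\end{thm}

Call a homogeneous vector $f\in U$ \emph{soft} if it is orthogonal to $C_2(U)$ under the invariant form. We must show that nonzero soft vectors have bounded weight. For soft $f$, the formula for adjoint vertex operators gives
\begin{equation}\label{eq:soft}
u_mf=0\qquad\text{if }u\in U\text{ and }m>\operatorname{wt}u .
\end{equation}
Moreover $L_1f=0$ and $L_2f$ is soft, because $L_{-1}U$ and $L_{-2}C_2(U)$ lie in $C_2(U)$.

In what follows, $f$ is a soft vector of norm one and of large weight $d$. Constants do not depend on $f$, on $d$, or on the insertion points. The norm of a vector in the completion of $M_\lambda$ is the sum of the norms of its homogeneous components. We write $z=e^{i\zeta}$ and call $\Im\zeta$ the \emph{height} of the point. Heights increase from left to right in a convergent product. Put
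\[
\rho(t)=\log\max\Big(1,\ \max_{\phi,\ m\geq0}e^{tm}\|\phi_mf\|\Big),\qquad0\leq t\leq1 .
\]
This function is convex and nondecreasing. It satisfies $\rho(0)\leq B\log d+O(1)$ and $\rho(t)\leq\rho(0)+td$.

\subsection{Estimates for products}
Let $F$ be a product of $n$ fields at heights $t_1<\dots<t_n\leq2$. Suppose that $t_1$ and all the gaps are at least $\sigma$. Summing the bounds of Proposition \ref{prop:energy} over the intermediate weights gives
\begin{equation}\label{eq:crude}
\|F(z)a\|\leq C\sigma^{-(2B+1)n}(1+w)^Be^{t_nw}\|a\|
\end{equation}
for $a$ of weight $w$.

\begin{lemma}\label{lem:bounds}
Let $P$ be a function in $n$ variables from Lemma \ref{lem:P}, and let $P^{[\nu]}$ be its part that lowers weight by $\nu$. Let $0\leq t\leq1/2n$.
\begin{enumerate}
\item If all heights lie in $[d^{-2},t]$, then $\|P(z)f\|\leq d^{O(1)}e^{\rho(nt)}$.
\item If $\nu\geq0$ and all heights lie in $[-t,t]$, then $\|P^{[\nu]}(z)f\|\leq Cd^{(2B+2)n}e^{\rho(2nt)}$.
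\item Let $\Xi=F(z)f$, with heights in $[\frac14d^{-1/2},1]$ and gaps at least $d^{-2}$. Apply to $\Xi$ a bounded number of further fields, whose heights are distinct bounded positive multiples of $d^{-2}$. The result has norm at most $d^{O(1)}(1+\|\Xi\|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $P(z)f=\sum_\bm P_\bm z_1^{-m_1}\cdots z_n^{-m_n}$ and $|\bm|=\sum|m_j|$. By Lemma \ref{lem:P}(1), $m_j\leq d+O(1)$. We claim that for $0\leq t\leq1$ and each $j$,
\begin{equation}\label{eq:coeff}
\|P_\bm\|\leq C(d+|\bm|)^{(2B+1)n}\,e^{\rho(t)-tm_j}.
\end{equation}
Put $\sigma=1/(d+|\bm|)$. Compute $P_\bm$ by Cauchy's formula on the torus where $z_j$ has height $t+n\sigma$ and the other points have heights $\sigma,\dots,(n-1)\sigma$. By Lemma \ref{lem:P}(1), it suffices to estimate products in which the field at $z_j$ acts first. Apply \eqref{eq:crude} to the remaining fields and to each component $\phi_mf$. The terms with $m\geq0$ are controlled by $\rho(t)$. Those with $m<0$ are controlled by Proposition \ref{prop:energy}, and are damped by $e^{\sigma m}$. This proves \eqref{eq:coeff}.

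For (1), the positive $m_j$ contribute a factor of at most $\exp(nt\max m_j)$, and the negative ones are damped by $\exp(m_j/d^2)$. Now sum \eqref{eq:coeff} with $nt$ in place of $t$. For (2), we have $\sum m_j=\nu+O(1)$. So $|\bm|\leq2n\max(m_1,\dots,m_n,0)+O(1)$, and there are $O(d^n)$ terms.

For (3), apply \eqref{eq:crude} to the components of $\Xi$ of weight $w\leq d^2$. To treat the others, lower all heights in $\Xi$ by $\frac18d^{-1/2}$ and use \eqref{eq:crude}. This shows that the component of weight $w$ has norm at most $d^{O(1)}\exp(2d-\frac18wd^{-1/2})$. The components with $w>d^2$ thus contribute $O(1)$.
\end{proof}

\subsection{High modes on soft vectors}
The next proposition is where we use that $\Lambda$ is finite.

\begin{prop}\label{prop:key}
For every $\ve\in(0,\frac12)$ and all large $d$, we have $\rho(d^{-\ve})\leq\log^2d$.
\end{prop}

\begin{proof}
Suppose that $\rho(d^{-\ve})>\log^2d$. We shall find a small cluster of fields that greatly enlarges $f$, and then add fields until the cluster maps $U$ to $U$. This will contradict \eqref{eq:soft}.

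Put $A=12/\ve$. Let $\eta>0$ be a small constant, depending only on the $p_i$, to be fixed in Step 3. Let $R$ be an integer that is large in terms of $A,r,\eta$. Finally, $d$ is large in terms of all these constants.

\smallskip
\emph{Step 1: choice of a cluster.} There is a $y$ with $d^{-\ve}\leq y$ and $R^3y\leq d^{-\ve/2}$ such that
\begin{equation}\label{eq:doubling}
\rho(R^3y)\leq R^A\rho(y).
\end{equation}
Otherwise iteration would give $\rho(d^{-\ve/2})\geq R^{-A}d^2$, which is impossible.

For $n\leq R$ and $0\leq t\leq y$, an \emph{$(n,t)$-configuration} is a set of at most $n$ points with $|\Re\zeta|\leq Ry$, whose heights are distinct elements of $\{t+d^{-2},\dots,t+nd^{-2}\}$. Let $G_n(t)$ be the supremum of $\log^+\|F(z)f\|$ over these configurations and all radially ordered products $F$.

The norm $\|F(e^{-t}z)f\|$ is a sum of exponentials in $t$, so its logarithm is convex. Also $G_n(0)=O(\log d)$ by \eqref{eq:crude}. Hence
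\begin{equation}\label{eq:convex}
G_n(t)\leq(t/y)\,G_n(y)+O(\log d).
\end{equation}
We have $G_1(y)\geq\rho(y)$. By Lemmas \ref{lem:P}(2) and \ref{lem:bounds}(1) and by \eqref{eq:doubling}, we have $G_R(y)\leq2R^A\rho(y)$. Since $R$ is large, there is an $n\leq R-r-1$ with
\[
G_{n+r+1}(y)\leq(1+\eta)G,\qquad\text{where }G=G_n(y).
\]
Note that $G\geq\rho(y)>\log^2d$, so that errors $O(\log d)$ are $o(G)$. Choose an $(n,y)$-configuration and a product such that $\Xi_0=F(z)f$ satisfies $\log\|\Xi_0\|\geq(1-\eta)G$.

\smallskip
\emph{Step 2: extra fields gain little.} Let $t\in\{y/2,y\}$. Take an $(n,t)$-configuration, and add at most $r+1$ points with $|\Re\zeta|\leq y$ and heights in $[Rd^{-2},t]$. We claim that every function $P$ of all these points satisfies
\begin{equation}\label{eq:sweep}
\log\|P(z)f\|\leq(t/y)G+2\eta G .
\end{equation}

Number the extra points by $j=n+1,n+2,\dots$. The function $\log^+\|P(z)f\|$ is bounded and subharmonic in each extra variable on the strip $jd^{-2}\leq\Im\zeta_j\leq t+jd^{-2}$. It is therefore at most its average against the product of the harmonic measures.

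The boundary configurations in which some point lies on an upper edge with $|\Re\zeta_j|>Ry$ have measure at most $C(r+1)e^{-R}$, with an absolute constant $C$. On them the function is at most $2R^AG$, by Lemma \ref{lem:bounds}(1) and \eqref{eq:doubling}. They contribute at most $\eta G/2$.

In any other boundary configuration, the original points and the points on upper edges form an $(n+r+1,t)$-configuration. The remaining points lie on lower edges. By Lemmas \ref{lem:P}(1) and \ref{lem:bounds}(3), the function is at most $G_{n+r+1}(t)+O(\log d)$ there. Now \eqref{eq:convex} gives \eqref{eq:sweep}.

\smallskip
\emph{Step 3: return to $U$.} The vector $\Xi_0$ lies in the completion of some $M_\lambda$. Choose fields $\phi^1,\dots,\phi^s$, with $s\leq r$, that lead from $\lambda$ to $0$. Put
\[
\zeta^j=iy\Big(1-\frac j{4r}\Big),\qquad z^j=e^{i\zeta^j},\qquad\Xi_j=\phi^j(z^j)\,\Xi_{j-1}.
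\]
Let $\phi'$ be the field that reverses $\phi^j$. Consider
\[
\Phi(\zeta)=(z-z^j)^{2h}\,\phi'(z)\,\Xi_j
\]
on the rectangle $|\Re\zeta|\leq y$, $Rd^{-2}\leq\Im\zeta\leq\Im\zeta^j+y/8r$. This rectangle contains $\zeta^j$ and no other insertion point. By \eqref{eq:pair}, $\Phi$ extends holomorphically to the $p_1p_2p_3$-fold cover of the rectangle branched at $\zeta^j$, and $\Phi(\zeta^j)=a\,\Xi_{j-1}$ with $a\neq0$.

On the boundary of the cover, $\log\|\Phi\|\leq(1+3\eta)G$ by \eqref{eq:sweep} and Lemma \ref{lem:P}(2). On the lower edge of the original sheet, $\log\|\Phi\|\leq\log^+\|\Xi_j\|+O(\log d)$ by Lemma \ref{lem:bounds}(3). Rescaling by $y$ shows that the harmonic measure of this edge, seen from $\zeta^j$, is at least a constant $\theta>0$ that depends only on the $p_i$.

Write $\log^+\|\Xi_j\|=(1-\eta_j)G$. The two-constants theorem, applied to the matrix coefficients of $\Phi$, gives
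\[
\eta_j\leq\max\big(0,\ (\eta_{j-1}+4\eta)/\theta\big),\qquad\eta_0\leq\eta .
\]
Fix $\eta\leq1/100$ so small that $r$ iterations give at most $1/10$. Then $\Xi=\Xi_s$ lies in the completion of $U$, and
\begin{equation}\label{eq:large}
\|\Xi\|\geq e^{0.9G}.
\end{equation}

\smallskip
\emph{Step 4: the contradiction.} Let $\Xi^{[\nu]}$ be the component of $\Xi$ of weight $d-\nu$. Lowering all heights by $y/2$ multiplies its norm by $e^{-\nu y/2}$, up to a bounded factor. By \eqref{eq:sweep} with $t=y/2$ and Lemma \ref{lem:P}(2),
\[
\sum_{\nu\leq G/2y}\|\Xi^{[\nu]}\|\leq e^{G/4}\,e^{G/2+3\eta G}\leq e^{0.8G}.
\]

Now let $\nu>G/2y$, and let $P$ be one of the functions that express $\Xi$. By Lemma \ref{lem:P}(3) and \eqref{eq:soft}, $P^{[\nu]}(z)f$ vanishes to order at least $\nu-K$ at $\zeta=0$. All our points satisfy $|\zeta|\leq2Ry$. Multiply all $\zeta$ by a complex number of modulus at most $2$. On this disc, Lemma \ref{lem:bounds}(2) and \eqref{eq:doubling} bound $\|P^{[\nu]}f\|$ by $d^{O(1)}\exp(R^AG)$. The Schwarz lemma gives
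\[
\|\Xi^{[\nu]}\|\leq d^{O(1)}\,2^{-G/2y}\exp(R^AG).
\]
There are at most $d$ such values of $\nu$, and $1/y\geq d^{\ve/2}$. So their total contribution tends to zero. This contradicts \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Put $u=L_{-2}^\ell\vac$. By Lemma \ref{lem:P}(3), $Y(u,1)$ is a fixed linear combination of derivatives at $(1,\dots,1)$ of functions $P$ in at most $n_0$ variables. Let $K'$ bound the orders of these derivatives.

Take $t=d^{-2\ve}$. Proposition \ref{prop:key} and convexity give $\rho(2n_0t)\leq B\log d+O(1)$. For $\nu\in\{0,2\ell\}$, Lemma \ref{lem:bounds}(2) and Cauchy's estimates give
\[
\|u_\nu f\|\leq Cd^{\,2\ve K'+(2B+2)n_0+B}.
\]
Since $B\geq8$, the exponent is less than $4Bn_0\leq\ell/2$ when $\ve$ is small. Thus every soft vector $f$ of large weight $d$ satisfies
\begin{equation}\label{eq:small}
\|u_0f\|\leq d^{\ell/2}\|f\|,\qquad\|u_{2\ell}f\|\leq d^{\ell/2}\|f\| .
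\end{equation}

Recall that $L_1f=0$ and that $L_mf=0$ for $m\geq3$. Put the modes of $u$ in PBW order, with these operators on the right. We find that $u_{2\ell}f=L_2^\ell f$. We also find that $u_0f-L_0^\ell f$ is a fixed finite linear combination of terms
\[
L_{-m_1}\cdots L_{-m_a}L_0^{\,b}L_2^{\,j}f,\qquad m_i>0,\quad a+b+j\leq\ell,\quad a+b<\ell .
\]

Suppose that there are nonzero soft vectors $f$ of arbitrarily large weight $d$. Replace $f$ by the soft vector $L_2^if$, where $0\leq i<\ell$ maximizes $d^{-i/2}\|L_2^if\|$, and let $d$ now denote its weight. By maximality and the second bound in \eqref{eq:small}, the new vector satisfies $\|L_2^jf\|\leq Cd^{j/2}\|f\|$ for $0\leq j\leq\ell$. Proposition \ref{prop:energy} then gives
\[
\|u_0f-d^\ell f\|\leq Cd^{\ell-1/2}\|f\| .
\]
This contradicts the first bound in \eqref{eq:small}.
\end{proof}

\section{The simple quotient $C_{k_1,k_2}$ and its character}\label{sec:simple}

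In \cite{CFL}, $C_{k_1,k_2}$ is defined as the simple quotient of the specialization of the two-parameter coset. A priori this specialization could be smaller than the coset at the given levels. The next theorem shows that the two agree in our case.

\begin{thm}\label{thm:identify}
Let $\kappa$ be a positive rational point with all $p_i\geq3$, and suppose that $U$ is $C_2$-cofinite. Then $\cH=U\cong C_{k_1,k_2}$.
\end{thm}

\begin{proof}
The Zhu algebra of $U$ is finite-dimensional, so the lowest weights of the nonzero $U$-modules $\cH^j$ lie in a finite set. The weight spaces of $\cH$ are finite-dimensional, so only finitely many $\cH^j$ are nonzero. Since $\cH$ is simple, $Y(a,z)b\neq0$ for all nonzero $a,b$ \cite[Proposition 11.9]{DL}. Thus $\cH^j\neq0$ implies $\cH^{mj}\neq0$ for all $m\geq1$, and hence $\cH=U$.

By \eqref{eq:pair}, no nonzero vector of $M_\lambda$ is killed by a field $\phi(z)$ leading to a neighbor of $\lambda$. Following a path to $0$, we see that every $M_\lambda$ lies in degree zero. For $\sum\lambda_i$ odd, the relative complex is zero.

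Call a module \emph{acyclic} if its cohomology lies in degree zero. Let $N$ be a tensor product of simple modules at two of the three levels, and let $k$ be the third level. Suppose that $N\otimes L_k(\lambda)$ is acyclic for $\lambda\leq p-2$. For $j<0$, \eqref{eq:ses} and \eqref{eq:shapiro} give surjections
\[
H^{j-1}(N\otimes L_k(\lambda_m))\twoheadrightarrow H^j(N\otimes L_k(\lambda_{m+1})).
\]
By induction on $m$, the cohomology of $N\otimes L_k(\lambda)$ vanishes in negative degrees for all $\lambda$; for $p\mid\lambda+1$ this is \eqref{eq:shapiro} itself. By duality it vanishes in positive degrees as well.

Apply this to the three factors in turn. Every tensor product of three modules with finitely many composition factors $L_{k_i}(\lambda)$ is then acyclic, and $H^0$ is exact in each factor. In particular, $H^0(W)\to U$ is surjective. Since $W$ is acyclic, the formation of $H^0(W)$ commutes with specialization at this point. So $H^0(W)$ is the specialization of the two-parameter coset, and $U$ is its simple quotient.
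\end{proof}

\subsection{The character}
Put $q=e^{2\pi i\tau}$ and $\xi=e^{\pi ix}$. Let $\epsilon(J)=\pm1$ for $J\equiv\pm1\bmod2p_i$. For $j\in\ZZ$ define
\[
\Theta_{i,j}(x)=\sum_{J\equiv\pm1\ (2p_i)}\epsilon(J)\,\xi^{J+j\kappa_i}q^{(J+j\kappa_i)^2/4\kappa_i},\qquad
\Pi(x)=\sum_{m\in\ZZ}(-1)^m\xi^{2m+1}q^{(2m+1)^2/8}.
\]
By \eqref{eq:ses}, the character of $L_{k_i}(\fg)$ is $\Theta_{i,0}/\Pi$. The supercharacter of the ghosts is $\Pi^2/(\xi-\xi^{-1})^2$. If $\cH=U$, then the character $\chi$ of $U$ is the Euler characteristic of the complex, so
\begin{equation}\label{eq:char}
\chi(\tau)=-\frac12\int_0^1\cE(x)\,dx,\qquad\cE=\frac{\Theta_{1,0}\Theta_{2,0}\Theta_{3,0}}\Pi .
\end{equation}

\begin{thm}\label{thm:irrational}
Given $\delta>0$, there is a polynomial $D'$ that vanishes identically on no oblique line, with the following property. If $\kappa\in T_\delta$ satisfies the hypotheses of Theorem \ref{thm:identify} and $D'(\kappa)\neq0$, then $\chi$ is the sum of a nonzero binary theta series and a modular function of weight zero. In this case $U$ is not rational.
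\end{thm}

\begin{proof}
Since $\sum\kappa_i=2$, we have
\[
\cE(x+j\tau)=(-1)^j\,\Theta_{1,j}(x)\Theta_{2,j}(x)\Theta_{3,j}(x)/\Pi(x).
\]
So $\cE$ has the periods $1$ and $N\tau$, where $N=2\operatorname{lcm}(p_1',p_2',p_3')$. Its poles are simple and lie in $\ZZ+\ZZ\tau$, and there is no pole at $0$. Up to constants, its residues are the quotients $\prod_i\Theta_{i,j}(0)/\eta(\tau)^3$, where $\eta(\tau)$ is Dedekind's function. These have weight zero.

The function $\vartheta=\sum_{j=0}^{N-1}\cE(x+j\tau)$ has the periods $1$ and $\tau$, and at most one simple pole. It is therefore independent of $x$. Integrating it along a horizontal segment and moving the contours, we find that $2N\chi+\vartheta$ is a constant linear combination of the residues.

Comparing the coefficients of $\xi$ in $\vartheta\,\Pi$ gives
\[
\vartheta=\sum_J(-1)^{(1-J_1-J_2-J_3)/2}\epsilon(J_1)\epsilon(J_2)\epsilon(J_3)\,q^{Q(J)},\qquad
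Q(J)=\sum_i\frac{J_i^2}{4\kappa_i}-\frac18\Big(\sum_iJ_i\Big)^2 .
\]
The sum runs over $J_i\equiv\pm1\bmod2p_i$, modulo translation by $N\kappa$. The form $Q$ is positive semidefinite, and its kernel is spanned by $\kappa$. So $\vartheta$ is a binary theta series with periodic coefficients.

We compute its coefficient at $q^{Q(1,1,1)}$. Write $J_i=\epsilon_i+\nu_i\kappa_i$, with $\epsilon_i=\pm1$ and $\nu_i\in2p_i'\ZZ$. If the $\nu_i$ are all equal, they are divisible by $N$. The contributing terms are then $J=\pm(1,1,1)$, and each contributes $-1$.

Suppose that the $\nu_i$ are not all equal. The equation $Q(J)=Q(1,1,1)$ reads
\begin{equation}\label{eq:conic}
4\sum_i\epsilon_i\nu_i+2\sum_i\nu_i^2\kappa_i-\Big(\sum_i(\epsilon_i+\nu_i\kappa_i)\Big)^2+9=0 .
\end{equation}
It depends only on the signs $\epsilon_i$ and the integers $\nu_i-\nu_j$. We have
\[
Q(\nu_1\kappa_1,\nu_2\kappa_2,\nu_3\kappa_3)=\tfrac18\sum_{i<j}\kappa_i\kappa_j(\nu_i-\nu_j)^2,
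\]
so only finitely many of these equations have solutions in $T_\delta$. If \eqref{eq:conic} holds along a line with direction $\alpha$, then $\sum\alpha_i=\sum\nu_i\alpha_i=\sum\nu_i^2\alpha_i=0$. This forces some $\alpha_i=0$, so the line is not oblique. Let $D'$ be the product of the finitely many left sides. Where $D'\neq0$ the coefficient is $-2$, and thus $\vartheta\neq0$.

By Poisson summation, $\vartheta(-1/\tau)$ is $\tau$ times a nonzero series in powers of $q$, whereas the residues transform into series in powers of $q$. So $\chi(-1/\tau)$ has a nonzero term linear in $\tau$. If $U$ were rational, Zhu's theorem \cite{Zhu} would express $\chi(-1/\tau)$ as a linear combination of characters, which have no such term.
\end{proof}

\begin{proof}[Proof of Main Theorems \ref{main1} and \ref{main2}]
For each oblique line $\mathfrak l$, apply Theorem \ref{thm:short} with $\ve=1/8B$ to obtain $n,\ell$ and $D$. The rational points of $T_\delta$ with some $p_i\leq n+1$ lie on finitely many lines $\kappa_i=\mathrm{const}$. Let $D_{\mathfrak l}$ be the product of $D$, $D'$ and the equations of these lines. It does not vanish identically on $\mathfrak l$.

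Let $Z_\delta$ be the common zero set of all the $D_{\mathfrak l}$. It is algebraic and contains no oblique line. At a rational point of $T_\delta\setminus Z_\delta$ some $D_{\mathfrak l}$ is nonzero. Theorems \ref{thm:short} and \ref{thm:criterion} then show that $U$ is $C_2$-cofinite, and Theorems \ref{thm:identify} and \ref{thm:irrational} give the remaining assertions.
\end{proof}

\begin{remark}\label{rem:center}
At $k_1=k_2=k_3=-4/3$ all three levels are admissible, but the conclusion of Main Theorem \ref{main2} fails. The generic coset has dimension $3$ in weight $4$. Each of the three affine singular vectors has weight $3$ and spans a copy of $E_2$, and it lowers the Euler characteristic in weight $4$ by one. So this Euler characteristic is zero. But $L_{-4}\vac\neq0$ in $U$, since $c=-24$. Hence $\cH\neq U$, and by the first paragraph of the proof of Theorem \ref{thm:identify}, $U$ is not $C_2$-cofinite. We do not know whether this is the only admissible point of the triangle where this happens.
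\end{remark}

\appendix
\section{Energy bounds}\label{app}

We prove Proposition \ref{prop:energy}. The method combines screened vertex operators \cite{Fe} with the usual estimates for free bosons; compare \cite{TL}.

Fix $\kappa=p/p'>0$ and $0\leq\lambda\leq p-2$. The Wakimoto module $\mathbb W(\lambda)$ is a Fock module for a $\beta\gamma$-system and a free boson $\varphi$, with modes $[a_m,a_n]=m\delta_{m,-n}$; see \cite{FBZ}. Give it the positive definite inner product in which the creation and annihilation operators of each oscillator are adjoint. Let $\mathbb V(\lambda)$ be the submodule generated by the highest weight vector. Its top level is $E_\lambda$, and it maps onto $L_k(\lambda)$.

In degree at most $D$, the vectors of $\mathbb V(\lambda)$ contain $O(D)$ oscillators. This is clear for the nonzero modes. The number of factors $\gamma_0$ is $O(D)$ because the $\fg$-weights are at least $-\lambda-2D$.

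With $x=(2\kappa)^{-1/2}$ and the standard basis $v_0,v_1$ of $E_1$, put
\[
\cY^+(v_j,z)=\gamma(z)^j\,{:}e^{x\varphi(z)}{:},\qquad
\cY^-(v_j,z)=\int\beta(t)\,{:}e^{-2x\varphi(t)}{:}\ \cY^+(v_j,z)\,dt .
\]
The second operator is needed for $\lambda\geq1$, and the integral is over a Pochhammer contour around $0$ and $z$. The screening current commutes with the affine currents up to a total derivative. So both operators satisfy \eqref{eq:ward} and \eqref{eq:kz}.

Their top components are nonzero. For $\cY^-$, the coefficient between the highest weight vectors is the integral of $t^{-\lambda/\kappa}(t-z)^{-1-1/\kappa}$. This is a nonzero multiple of
\[
\big(\Gamma(\lambda/\kappa)\,\Gamma(1+1/\kappa)\,\Gamma(1-(\lambda+1)/\kappa)\big)^{-1},
\]
which is nonzero since $(\lambda+1)/\kappa\notin\ZZ$. By \eqref{eq:kz} and \eqref{eq:ward}, the operators map $\mathbb V(\lambda)$ into $\mathbb V(\lambda\pm1)\{z\}$. Up to scalars, they induce the given intertwining operators on the simple quotients.

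We now estimate their components between degrees at most $D$, at $z=1$. First let $|t|=1$. Only the boson modes $a_m$ with $|m|\leq D$ contribute. With these modes, the normally ordered exponential is $e^{\mathbf a^\dagger}e^{-\mathbf a}$, where
\[
\mathbf a=\sum_{m=1}^D\frac{x-2xt^{-m}}m\,a_m .
\]
This is $\exp(\frac12[\mathbf a,\mathbf a^\dagger])$ times a unitary operator, so its norm is at most $(eD)^{9/4\kappa}$. Each of $\beta(t)$ and $\gamma(1)$ contributes $O(D)$ modes of norm $O(D^{1/2})$.

The normally ordered part of the integrand is a Laurent polynomial in $t$ of degree $O(D)$. So the same bounds hold for $|t|=1+O(1/D)$. Build the Pochhammer contour from the circles $|t|=1-1/D$ and $|t-1|=1/D$. On it the scalar factors are $O(D^{1+1/\kappa})$. Altogether, the components of $\cY^\pm$ have norm $O(D^{4+4/\kappa})$.

Give the ghosts their Fock inner product, and give each $M_\lambda$ its norm as a subquotient of the tensor product of three Wakimoto modules and the ghosts. Operator bounds pass to subquotients. A field $\phi$ acts on two tensor factors, so the first inequality of Proposition \ref{prop:energy} follows.

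Finally, $L_m$ is at most quadratic in the normalized oscillators. For fixed $m$, the term involving the $j$th oscillator has coefficient $O(1+|j|)$, and all but finitely many terms are products of a creation and an annihilation operator. Let $N_j$ count the oscillators of index $j$, and put $\mathcal N=1+\sum_j(1+|j|)N_j$. The Cauchy--Schwarz inequality gives
\[
|\langle a',L_ma\rangle|\leq C_m\|\mathcal N^{1/2}a'\|\,\|\mathcal N^{1/2}a\| .
\]
On the subspaces under consideration, $\mathcal N=O(1+w)$ in weight $w$. This proves the second inequality.\qed

\begin{thebibliography}{DRXZ}

\bibitem[Abe]{Abe} T. Abe, \emph{A $\ZZ_2$-orbifold model of the symplectic fermionic vertex operator superalgebra}, Math. Z. 255 (2007).

\bibitem[AM]{AM} D. Adamovi\'c and A. Milas, \emph{On the triplet vertex algebra $\mathcal W(p)$}, Adv. Math. 217 (2008).

\bibitem[AV]{AV} D. Adamovi\'c and I. Vukorepa, \emph{A $C_2$-cofinite non-rational principal $W$-algebra of type $D_4$}, arXiv:2611.28661.

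\bibitem[ACL]{ACL} T. Arakawa, T. Creutzig and A. Linshaw, \emph{$W$-algebras as coset vertex algebras}, Invent. Math. 218 (2019).

\bibitem[Be]{Be} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[BN]{BN} M. Buican and T. Nishinaka, \emph{Conformal manifolds in four dimensions and chiral algebras}, J. Phys. A 49 (2016).

\bibitem[CFL]{CFL} T. Creutzig, B. Feigin and A. Linshaw, \emph{$N=4$ superconformal algebras and diagonal cosets}, arXiv:1910.01228.

\bibitem[CHY]{CHY} T. Creutzig, Y.-Z. Huang and J. Yang, \emph{Braided tensor categories of admissible modules for affine Lie algebras}, Comm. Math. Phys. 362 (2018).

\bibitem[De]{De} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, 1970.

\bibitem[DL]{DL} C. Dong and J. Lepowsky, \emph{Generalized vertex algebras and relative vertex operators}, Birkh\"auser, 1993.

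\bibitem[DRXZ]{DRXZ} C. Dong, L. Ren, F. Xu and Y. Zhu, \emph{The equivalence of rationality and $C_2$-cofiniteness for unitary vertex operator algebras}, arXiv:2612.44915.

\bibitem[FS]{FS} B. Feigin and A. Semikhatov, \emph{The $\widehat{sl}(2)\oplus\widehat{sl}(2)/\widehat{sl}(2)$ coset theory as a Hamiltonian reduction of $\widehat D(2|1;\alpha)$}, arXiv:hep-th/0102078.

\bibitem[Fe]{Fe} G. Felder, \emph{BRST approach to minimal models}, Nuclear Phys. B 317 (1989).

\bibitem[FBZ]{FBZ} E. Frenkel and D. Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[FGZ]{FGZ} I. Frenkel, H. Garland and G. Zuckerman, \emph{Semi-infinite cohomology and string theory}, Proc. Nat. Acad. Sci. USA 83 (1986).

\bibitem[Hu]{Hu} Y.-Z. Huang, \emph{Cofiniteness conditions, projective covers and the logarithmic tensor product theory}, J. Pure Appl. Algebra 213 (2009).

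\bibitem[LD]{LD} \emph{Logarithmic minimal $W$-algebras of type $D$}, arXiv:2612.15601.

\bibitem[MY]{MY} R. McRae and J. Yang, \emph{The non-semisimple Kazhdan--Lusztig category for affine $\fsl_2$ at admissible levels}, arXiv:2312.01088.

\bibitem[Mi]{Mi} M. Miyamoto, \emph{$C_2$-cofiniteness of cyclic-orbifold models}, Comm. Math. Phys. 335 (2015).

\bibitem[Ri]{Ri} A. Riesen, \emph{Associated varieties of finite-group orbifolds}, arXiv:2611.03611.

\bibitem[TL]{TL} V. Toledano Laredo, \emph{Fusion of positive energy representations of $L\mathrm{Spin}_{2n}$}, Ph.D. thesis, Cambridge, 1997.

\bibitem[TK]{TK} A. Tsuchiya and Y. Kanie, \emph{Vertex operators in conformal field theory on $\mathbb P^1$ and monodromy representations of braid group}, Adv. Stud. Pure Math. 16 (1988).

\bibitem[TW]{TW} A. Tsuchiya and S. Wood, \emph{On the extended $W$-algebra of type $\fsl_2$ at positive rational level}, Int. Math. Res. Not. (2015).

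\bibitem[Vo]{Vo} A. Voronov, \emph{Semi-infinite induction and Wakimoto modules}, Amer. J. Math. 121 (1999).

\bibitem[We]{We} H. Weyl, \emph{The classical groups}, Princeton University Press, 1946.

\bibitem[Yo]{Yo} Y. Yoshida, \emph{SCFT/VOA correspondence and R-twisted reductions of $(A_2,D_{3n-2})$ Argyres--Douglas theories}, arXiv:2609.04099.

\bibitem[Zhu]{Zhu} Y. Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. 9 (1996).

\end{thebibliography}

\end{document}
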